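\documentclass[12pt]{article}
\usepackage{amssymb}
\usepackage[leqno]{amsmath}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Is}{\mathrm{IS}}
\newcommand{\cf}{\operatorname{cf}}
\newcommand{\lev}{\operatorname{lev}}
\newcommand{\spec}{\operatorname{sp}}
\newcommand{\gwf}{\mathcal{G}_{wf}}
\newcommand{\gwqo}{\mathcal{G}_{wqo}}
\newcommand{\gbqo}{\mathcal{G}_{bqo}}
\newcommand{\classw}{\mathcal{B}}
\newcommand{\WQO}{\mathcal{WQO}}
\newcommand{\BQO}{\mathcal{BQO}}
\newcommand{\setn}[2]{\{#1 : #2\}}

\begin{document}

\begin{center}
{\Large\bf The poset algebra of every well quasi-ordering\\[1mm] is better generated}

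\vspace{3mm}
{\bf (Claude. Autonomous unpublished manuscript)}
\end{center}

\begin{abstract}
Let $F(P)$ be the free Boolean algebra over a poset $P$, and let $L(P)$ be its sublattice generated by $P$. Abraham, Bonnet and Kubi\'s proved that if $P$ is a countable well quasi-ordering, then $F(P)$ is generated by a better quasi-ordered sublattice of $L(P)$. We prove this for well quasi-orderings of every cardinality. It follows that a Boolean algebra with a well quasi-ordered set of generators has a better quasi-ordered lattice of generators.

The first step is a decomposition theorem: every well quasi-ordering is a countable union of sets each of which has an order-reflecting map into a finite product of ordinals. In particular, every well quasi-ordering is a countable union of better quasi-orderings. This proves the ABK Conjecture.
\end{abstract}

\noindent{\footnotesize{\bf Mathematics Subject Classification 2020.}
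{\bf Primary:} 06A06, 03G05. {\bf Secondary:} 03E05, 06E05, 54G12.}

\section{Introduction}

A well quasi-ordering need not be a better quasi-ordering, as the poset of Rado~\cite{rado} shows. Abraham, Bonnet and Kubi\'s~\cite{ABK} proposed two senses in which the two notions might still be close. One concerns partitions of the poset, and the other concerns generators of its Boolean algebra. In this paper we confirm both, in ZFC. We first give the definitions needed to state the results.

A poset is {\it well quasi-ordered} ({\it wqo}) if every sequence $p_0,p_1,\dots$ in it has terms $p_n\le p_m$ with $n<m$. The definition of a {\it better quasi-ordering} ({\it bqo}), due to Nash-Williams~\cite{NW2}, is recalled in Section~\ref{S2}. The corresponding classes of posets are $\WQO$ and $\BQO$. Order-preserving maps are called {\it monotone}, and products are ordered coordinatewise. We write $\Is(P)$ for the set of initial segments of $P$, ordered by inclusion.

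The {\it poset algebra} $F(P)$ of~\cite{ABKR} is the Boolean algebra presented by generators $x_p$, for $p\in P$, and relations $x_p\le x_q$, for $p\le q$. Thus a monotone map from $P$ into a Boolean algebra induces a homomorphism defined on $F(P)$. The sublattice generated by the elements $x_p$ is denoted by $L(P)$. A Boolean algebra is {\it better generated} if it is generated by a bqo sublattice. The following classes were introduced in~\cite{ABK}.

\begin{definition}
A poset $P$ belongs to $\gwf$, $\gwqo$ or $\gbqo$ if $F(P)$ is generated by a sublattice which is, respectively, well founded, wqo or bqo. It belongs to $\gwqo^+$ or $\gbqo^+$ if the wqo or bqo sublattice can be chosen inside $L(P)$. The class $\gbqo^+$ is also denoted by $\classw$.
\end{definition}

Our starting points are \cite[Theorems 2.1 and 2.12]{ABK} and \cite[Theorem 2.5]{ABK}.

\begin{thmA}
Every member of $\gwqo^+$ is wqo, and every countable wqo belongs to $\classw$.
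\end{thmA}

\begin{thmB}
If $P$ is wqo, then $L(P)$ is well founded and is covered by countably many wqo subsets.
\end{thmB}

The same paper shows that $\classw$ is closed under monotone images, finite products, and lexicographic sums over a bqo. It states two conjectures.
\begin{enumerate}
\item Every wqo is a countable union of bqos.
\item Every wqo belongs to $\gbqo$, or at least to $\gwqo$.
\end{enumerate}
It also asks, in Question~1.2, whether every wqo even belongs to $\classw$. The first statement is now called the ABK Conjecture. The closest work on it that we know is by Abraham, Bonnet, D\v{z}amonja and Pouzet~\cite{ABDP}. They proved that the wqos satisfying it are closed under several operations, including lexicographic sums and Dress--Schiffels products, and they left the conjecture open.

We prove the following for an arbitrary wqo $P$.
\begin{itemize}
\item[(I)] {\it $F(P)$ is generated by a bqo sublattice of $L(P)$} (Theorem~\ref{thm-main}).
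\item[(II)] {\it $P$ is a countable union of sets which have order-reflecting maps into finite products of ordinals. In particular, $P$ is a countable union of bqos} (Theorem~\ref{thm-dec}).
\end{itemize}
So countability can be dropped from Theorem~A, which becomes a characterization of well quasi-orderings. In Theorem~B the wqo subsets can be replaced by bqo sublattices (Corollary~\ref{cor-L}). Both conjectures hold, and all parts of \cite[Question~1.2]{ABK} are answered (Corollary~\ref{cor-classes}). The classes are related as follows:
\[
\BQO\ \subsetneq\ \WQO=\gbqo^+=\gwqo^+\ \subsetneq\ \gbqo=\gwqo\ \subsetneq\ \gwf .
\]
The equalities are proved here. The strict inclusions are witnessed in~\cite{ABK} by Rado's poset, $\omega^*$ and $\omega^*\cdot\omega_1$. We do not address the embedding problem \cite[Question~1.3]{ABK}.

Statement (II) has a short proof, given in Section~\ref{S2}. Section~\ref{S3} uses it to analyse initial segments of $P$ which depend monotonically on finitely many ordinals. Statement (I) is proved in Section~\ref{S4}. Section~\ref{S5} contains two examples. The first shows that the number of factors in (II) cannot be bounded. The second shows that a well-founded generating lattice which is a countable union of bqos does not suffice to make a Boolean algebra better generated.

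Several of our tools have earlier sources. Ideals of a wqo were used to study better quasi-ordering by Pouzet and Sauer~\cite{PS}; we use only the countably directed ones. Lemma~\ref{lem-spec} is a weak form of Pouzet's theorem on cofinal subsets of directed posets without infinite antichains (see~\cite{MP}), and we include a direct proof. In Section~\ref{S4} we enlarge each generator by sets that have already been dealt with. This extends the device of \cite[Lemma~2.11]{ABK}. Case~1 of that construction is modelled on the walks of Todor\v{c}evi\'c~\cite{tod}.

\section{Decomposition of well quasi-orderings}\label{S2}

We use the topological definition of bqo, due to Simpson; see~\cite{peq} for its equivalence with the definition by barriers. For an infinite $S\subseteq\omega$, let $[S]^\omega$ be the set of infinite subsets of $S$. For $X\in[S]^\omega$ put $X^-=X\setminus\{\min X\}$. An {\it array} is a locally constant function $f$ on some $[S]^\omega$; that is, each value $f(X)$ is determined by a finite initial segment of $X$. A poset $Q$ is bqo if for every array $f$ with values in $Q$ there is $X$ such that $f(X)\le f(X^-)$.

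We collect the known facts that we need.

\begin{proposition}\label{prop-facts}
{\rm (a)} An array on $[S]^\omega$ with finitely many values is constant on $[S']^\omega$ for some infinite $S'\subseteq S$. Hence, if $f$ is an array in a bqo, then $S'$ can be chosen so that $f(X)\le f(X^-)$ for all $X\in[S']^\omega$.

{\rm (b)} If an array satisfies $f(X)=f(X^-)$ for all $X$, then it is constant.

{\rm (c)} Ordinals are bqo, and every bqo is wqo. Subsets, monotone images and finite products of bqos are bqo. So is a poset covered by finitely many bqo subsets.

{\rm (d)} The sublattice generated by a bqo subset of a Boolean algebra is bqo.

{\rm (e)} If $P$ is wqo, then $\Is(P)$ is well founded, and every final segment of $P$ is generated by its finitely many minimal elements.
\end{proposition}

\begin{proof}
Part (a) is the Nash-Williams partition theorem~\cite{NW1}. For (c) and (e) see~\cite{milner,peq}, and for (d) see \cite[Proposition~2.3(c)]{ABK}. For (b), let $s$ and $t$ be initial segments determining $f(X)$ and $f(Y)$, and let $Z\in[S]^\omega$ lie above both. Then $f(X)=f(s\cup Z)=f(Z)=f(t\cup Z)=f(Y)$.
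\end{proof}

A {\it coding of length} $d<\omega$ of a poset $Q$ is a map $\varphi$ from $Q$ to $d$-tuples of ordinals which reflects the order:
\[
\varphi(p)\le\varphi(q)\ \Longrightarrow\ p\le q .
\]
A poset with a coding is a monotone image of a subset of a finite product of ordinals, so it is bqo.

For a poset $W$, let $W^\sigma$ be the set of all $J\in\Is(W)$ such that every countable subset of $J$ has an upper bound in $J$. We order $W^\sigma$ by inclusion. Throughout, $\chi$ is a sufficiently large regular cardinal.

\begin{lemma}\label{lem-sigma}
Let $W$ be wqo.

{\rm (a)} $W^\sigma$ is wqo.

{\rm (b)} Let $W\in N\prec H(\chi)$ and $w\in W$. Then there is $J\in W^\sigma\cap N$ such that $w\in J$ and $w$ is an upper bound of $J\cap N$.
\end{lemma}

\begin{proof}
(a) Suppose that $J_n\in W^\sigma$ and $J_n\not\subseteq J_m$ whenever $n<m$. Choose $w_{n,m}\in J_n\setminus J_m$, and let $w_n\in J_n$ be an upper bound of $\setn{w_{n,m}}{m>n}$. For $n<m$ we have $w_n\notin J_m$, and so $w_n\not\le w_m$. This is impossible in a wqo.

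(b) By Proposition~\ref{prop-facts}(e), there is a minimal $J\in\Is(W)\cap N$ containing $w$. If $a\in J\cap N$, then $\setn{x\in J}{a\not\le x}$ is a smaller initial segment which belongs to $N$. So it omits $w$, which means that $a\le w$.

Suppose that $J$ has a countable subset with no upper bound in $J$. By elementarity, some such subset $A$ belongs to $N$. Being countable, $A$ is contained in $N$. Then $w$ bounds $A$, a contradiction.
\end{proof}

\begin{theorem}\label{thm-dec}
Every well quasi-ordering has a partition into countably many sets, each of which has a coding. In particular, it is a countable union of better quasi-orderings.
\end{theorem}

\begin{proof}
We use induction on the cardinality $\mu$ of the wqo $P$. If $\mu$ is countable, partition $P$ into singletons. Assume that $\mu$ is uncountable. Put $W_0=P$ and $W_{i+1}=W_i^\sigma$. All these posets are wqo, by Lemma~\ref{lem-sigma}(a).

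Take a continuous increasing chain $\langle N_\alpha:\alpha<\mu\rangle$ of elementary submodels of $H(\chi)$, each of size less than $\mu$, such that every $W_i$ belongs to $N_0$ and $P\subseteq\bigcup_\alpha N_\alpha$. For $x\in\bigcup_\alpha N_\alpha$, let $\lev(x)$ be the least $\alpha$ with $x\in N_\alpha$. This {\it level} is $0$ or a successor. By the induction hypothesis, each $W_i\cap N_\alpha$ has a partition into sets $W_{i,\alpha,m}$, $m<\omega$, with codings $\varphi_{i,\alpha,m}$.

To each $p\in P$ we attach a sequence $p_0,\dots,p_n$ with $p_i\in W_i$. Let $p_0=p$. If $\lev(p_i)=0$, stop. If $\lev(p_i)=\alpha+1$, use Lemma~\ref{lem-sigma}(b) to choose $p_{i+1}\in W_{i+1}\cap N_\alpha$ such that
\begin{equation}\label{eq-type}
p_i\in p_{i+1},\quad\text{and}\quad x\le p_i\ \text{ for all } x\in p_{i+1}\cap N_\alpha .
\end{equation}
The levels decrease, so the sequence is finite. Let $\alpha_i=\lev(p_i)$, let $m_i$ be such that $p_i\in W_{i,\alpha_i,m_i}$, and let $d_i$ be the length of $\varphi_{i,\alpha_i,m_i}$. The {\it colour} of $p$ is the sequence $\langle(m_i,d_i):i\le n\rangle$. Let $\varphi(p)$ be the concatenation of the tuples
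\[
\langle\alpha_i\rangle^\frown\varphi_{i,\alpha_i,m_i}(p_i),\qquad i\le n .
\]
There are countably many colours. We show that $\varphi$ is a coding on each colour class.

Let $p$ and $q$ have the same colour, and suppose that $\varphi(p)\le\varphi(q)$. Then $\lev(p_i)\le\lev(q_i)$ for all $i\le n$, with equality for $i=n$. Let $j$ be the least index at which equality holds. The elements $p_j$ and $q_j$ lie in the same set $W_{j,\alpha,m}$, and $\varphi_{j,\alpha,m}(p_j)\le\varphi_{j,\alpha,m}(q_j)$. Hence $p_j\le q_j$.

Now let $i<j$, and suppose that $p_{i+1}\le q_{i+1}$, that is, $p_{i+1}\subseteq q_{i+1}$. Since $\lev(p_i)<\lev(q_i)$, we can write $\lev(q_i)=\beta+1$, and $p_i\in N_\beta$. Thus $p_i\in q_{i+1}\cap N_\beta$, and (\ref{eq-type}) for $q$ gives $p_i\le q_i$. By downward induction, $p\le q$.
\end{proof}

\begin{corollary}\label{cor-L}
If $P$ is wqo, then $L(P)$ is the union of an increasing sequence of bqo sublattices.
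\end{corollary}

\begin{proof}
Write $P=\bigcup_m P_m$ with each $P_m$ bqo. By Proposition~\ref{prop-facts}(c) and (d), the lattice generated by $\setn{x_p}{p\in P_0\cup\dots\cup P_m}$ is bqo.
\end{proof}

\section{Monotone families of initial segments}\label{S3}

For an initial segment $D$ of a poset, let $\spec(D)$ be the set of infinite regular cardinals $\kappa$ such that $D$ is the union of a monotone $\kappa$-sequence of initial segments properly contained in $D$.

\begin{lemma}\label{lem-spec}
If $D$ is an initial segment of a wqo, then $\spec(D)$ is finite.
\end{lemma}

\begin{proof}
Otherwise there are uncountable $\kappa_0<\kappa_1<\cdots$ in $\spec(D)$. Sending $p\in D$ to the first index at which it enters a witnessing sequence, we get monotone maps $r_n:D\to\kappa_n$ with unbounded range. The map $(r_0,\dots,r_{m-1})$ takes fewer than $\kappa_m$ values. So there is $Q_m\subseteq D$ on which $r_m$ is unbounded and each $r_n$ with $n<m$ has a constant value $\delta_{n,m}$. Choose $p_n\in Q_n$ with $r_n(p_n)>\sup_{m>n}\delta_{n,m}$. Then $p_n\not\le p_m$ whenever $n<m$, a contradiction.
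\end{proof}

Until the end of the proof of Proposition~\ref{prop-good}, we fix a wqo $P$. By Theorem~\ref{thm-dec}, we also fix an infinite cardinal $\lambda$, a partition $P=\bigcup_{m<\omega}P_m$, and codings $\varphi_m:P_m\to\lambda^{d_m}$. For $I\in\Is(P)$ and $\bar\gamma\in\lambda^{d_m}$ put
\begin{align*}
\nu_m(I)&=\setn{\bar\delta\in\lambda^{d_m}}{\bar\delta\le\varphi_m(q)\text{ for some }q\in I\cap P_m},\\
e_m(\bar\gamma)&=\setn{p\in P}{\text{there is no }q\in P_m\text{ with }q\le p\text{ and }\bar\gamma\le\varphi_m(q)} .
\end{align*}
The map $\nu_m:\Is(P)\to\Is(\lambda^{d_m})$ preserves unions, and $e_m:\lambda^{d_m}\to\Is(P)$ is monotone. For $I,J\in\Is(P)$ we have
\begin{gather}
I\subseteq J\iff \nu_m(I)\subseteq\nu_m(J)\text{ for all }m,\label{eq-nu}\\
I\subseteq e_m(\bar\gamma)\iff\bar\gamma\notin\nu_m(I).\label{eq-e}
\end{gather}
The first equivalence holds because the maps $\varphi_m$ are codings. The second is immediate from the definitions.

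For each limit ordinal $\theta\le\lambda$, fix a strictly increasing, continuous, cofinal map $c_\theta:\cf\theta\to\theta$. We set $c_\theta(\eta)=\theta$ for $\eta\ge\cf\theta$.

A {\it type} is a sequence $\bar\kappa=(\kappa_1\le\dots\le\kappa_t)$ of uncountable regular cardinals $\le\lambda$, where $t\ge0$. We write $\Pi\bar\kappa=\kappa_1\times\dots\times\kappa_t$; an empty product has one element. The notation $\bar\alpha\ll\bar\xi$ means that $\alpha_i<\xi_i$ for all $i$.

A {\it box} in $\lambda^d$ is a product of $d$ ordinals $\le\lambda$, called its sides. A {\it formal box} of type $\bar\kappa$ is a $d$-tuple $b$ of expressions, also called sides. Each is either a constant $\theta\le\lambda$, or has the form $c_\theta(\xi_i)$ with $\cf\theta=\kappa_i$. In both cases $\theta$ is the {\it height} of the side. Substituting a tuple $\bar\xi\in\Pi\bar\kappa$ gives a box $b(\bar\xi)$.

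\begin{lemma}\label{lem-box}
Let $\bar\kappa$ be a type and let $H:\Pi\bar\kappa\to\Is(\lambda^d)$ be monotone. There are clubs $C_i\subseteq\kappa_i$ and a finite set $\Sigma$ of formal boxes such that
\[
\bigcup_{\bar\alpha\ll\bar\xi}H(\bar\alpha)=\bigcup_{b\in\Sigma}b(\bar\xi)
\]
whenever $\xi_1<\dots<\xi_t$ and $\xi_i\in C_i$ for all $i$.
\end{lemma}

\begin{proof}
We use induction on $t$. For $t=0$ the claim is that every initial segment of $\lambda^d$ is a finite union of boxes. By Proposition~\ref{prop-facts}(e), such a segment is a finite intersection of sets $\setn{\bar\delta}{\bar\gamma\not\le\bar\delta}$. Each of these is a union of $d$ boxes, and the intersection of two boxes is a box.

Let $t>0$. For each $\alpha<\kappa_1$, apply the induction hypothesis to $H(\alpha,\cdot)$. We obtain clubs $C_i^\alpha$, for $i\ge2$, and a finite list $b^{\alpha,1},b^{\alpha,2},\dots$ of formal boxes in the variables $\xi_2,\dots,\xi_t$. Every $\kappa_1$-sequence of ordinals has a subsequence of length $\kappa_1$ which is constant or strictly increasing. So there is an unbounded $Y\subseteq\kappa_1$ such that the lists for $\alpha\in Y$ have the same length, and the following holds for each $s$ and $j$, as $\alpha$ ranges over $Y$:
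\begin{itemize}
\item the $j$-th side of $b^{\alpha,s}$ is always a constant, or always involves the same variable $\xi_i$;
\item its height $\theta^\alpha$ is either independent of $\alpha$ or strictly increasing.
\end{itemize}
Define a formal box $b^s$ side by side. If the height is independent of $\alpha$, keep the common side. Otherwise $\theta=\sup_{\alpha\in Y}\theta^\alpha$ has cofinality $\kappa_1$, and we take the side $c_\theta(\xi_1)$. Let $\Sigma$ consist of the formal boxes $b^s$.

Choose $C_1$ so that, for $\xi\in C_1$, the set $Y\cap\xi$ is cofinal in the limit ordinal $\xi$, and $\sup_{\alpha\in Y\cap\xi}\theta^\alpha=c_\theta(\xi)$ for every side with increasing heights. For $i\ge2$ and $\alpha\in Y$, remove a bounded part of $C_i^\alpha$ to ensure that, for every such side involving $\xi_i$,
\[
\theta^{\alpha'}\le c_{\theta^\alpha}(\xi)\le\theta^\alpha
\qquad(\xi\in C_i^\alpha,\ \alpha'\in Y\cap\alpha).
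\]
This is possible since $\alpha<\kappa_i$. Let $C_i$ be the diagonal intersection of the clubs $C_i^\alpha$, $\alpha\in Y$.

If $\bar\xi$ is as in the statement, then
\[
\bigcup_{\bar\alpha\ll\bar\xi}H(\bar\alpha)=\bigcup_s\ \bigcup_{\alpha\in Y\cap\xi_1}b^{\alpha,s}(\xi_2,\dots,\xi_t).
\]
For fixed $s$, the sides of the boxes on the right are monotone in $\alpha$, and their suprema are the sides of $b^s(\bar\xi)$. So the inner union is $b^s(\bar\xi)$.
\end{proof}

From now on, a {\it model} is a countable $M\prec H(\chi)$ which has $P$, $\lambda$, $\langle\varphi_m\rangle_m$ and $\langle c_\theta\rangle_\theta$ as elements. If $\theta\in M$, $\theta\le\lambda$ and $\cf\theta>\omega$, let $C(M,\theta)$ be the intersection of all clubs of $\theta$ which belong to $M$. It is a club of limit ordinals, each greater than every member of $M\cap\theta$. Images and preimages of clubs under $c_\theta$ are clubs, so
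\begin{equation}\label{eq-club}
C(M,\theta)=c_\theta[\,C(M,\cf\theta)\,].
\end{equation}
Also, if $\kappa<\kappa'\le\lambda$ are uncountable regular cardinals in $M$, then
\begin{equation}\label{eq-sep}
\zeta<\kappa<\zeta'\quad\text{for all }\zeta\in C(M,\kappa)\text{ and }\zeta'\in C(M,\kappa').
\end{equation}

An {\it $M$-frame} of type $\bar\kappa\in M$ is a sequence $\xi_1<\dots<\xi_t$ with $\xi_i\in C(M,\kappa_i)$. A monotone map $H$ from $\Pi\bar\kappa$ to the initial segments of a poset is {\it continuous} if $H(\bar\xi)=\bigcup_{\bar\alpha\ll\bar\xi}H(\bar\alpha)$ whenever all the $\xi_i$ are limit ordinals.

If $H:\Pi\bar\kappa\to\Is(\lambda^d)$ is continuous and belongs to $M$, then the clubs and the set $\Sigma$ of Lemma~\ref{lem-box} can be found in $M$. Thus $H(\bar\xi)=\bigcup_{b\in\Sigma}b(\bar\xi)$ for all $M$-frames $\bar\xi$ of type $\bar\kappa$. We say that $\Sigma$ {\it represents} $H$. We may assume that no member of $\Sigma$ has the constant $0$ as a side.

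\begin{lemma}\label{lem-ind}
Let $M$ be a model, and let $H,H'\in M$ be continuous maps on $\Pi\bar\kappa$, both into $\Is(\lambda^d)$ or both into $\Is(P)$. If $H(\bar\xi)\subseteq H'(\bar\xi)$ holds for one $M$-frame of type $\bar\kappa$, then it holds for all of them.
\end{lemma}

\begin{proof}
By (\ref{eq-nu}), and since $\nu_m$ preserves unions, it suffices to treat maps into $\Is(\lambda^d)$. Represent $H$ and $H'$ by sets in $M$. A nonempty box is directed, so it is contained in a finite union of boxes only if it is contained in one of them. Hence the truth of $H(\bar\xi)\subseteq H'(\bar\xi)$ depends only on how the values of the sides compare.

These comparisons do not depend on the frame. If two sides in $M$ have heights $\theta<\theta'$, then the value of the first is at most $\theta$, and that of the second exceeds $\theta$. For sides of the same height, $c_\theta(\xi_i)<c_\theta(\xi_j)$ if $i<j$, and every $c_\theta(\xi_i)$ is less than $\theta$.
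\end{proof}

The next lemma gives a countable list of monotone maps which detect, for all frames at once, that an initial segment fails to contain $H(\bar\xi)$. It is essential that all the maps have the same finite list of arguments.

\begin{lemma}\label{lem-test}
Let $M$ be a model and let $H:\Pi\bar\kappa\to\Is(P)$ be a continuous map in $M$. There are $r<\omega$, a finite or infinite sequence $E_0,E_1,\dots$ of monotone maps $\lambda^r\to\Is(P)$, each belonging to $M$, and boxes $A(\bar\xi)\subseteq\lambda^r$, such that for every $M$-frame $\bar\xi$ of type $\bar\kappa$:

{\rm (a)} $H(\bar\xi)\not\subseteq E_n(\bar\eta)$ for all $n$ and all $\bar\eta\in A(\bar\xi)$;

{\rm (b)} if $I\in\Is(P)$ and $H(\bar\xi)\not\subseteq I$, then $I\subseteq E_n(\bar\eta)$ for some $n$ and some $\bar\eta\in A(\bar\xi)$.
\end{lemma}

\begin{proof}
Fix one $M$-frame $\bar\xi^0$ of type $\bar\kappa$, and put
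\[
T=\setn{\kappa\in\spec(H(\bar\xi^0))\cap M}{\kappa\le\lambda}.
\]
By Lemma~\ref{lem-spec}, $T$ is finite, so $T\in M$. Let $r=t+|T|$. Name the coordinates of $\bar\eta\in\lambda^r$ as $\eta_1,\dots,\eta_t$ and $\eta_\kappa$, $\kappa\in T$. For $\bar\xi\in\Pi\bar\kappa$ put
\[
A(\bar\xi)=\xi_1\times\dots\times\xi_t\times\prod_{\kappa\in T}\kappa .
\]
Let $\Sigma_m\in M$ represent $\nu_m\circ H$, and enumerate all pairs $(m,b)$ with $b\in\Sigma_m$. Suppose that $(m,b)$ is the $n$-th pair. For $\bar\eta\in\lambda^r$, form a box $b[\bar\eta]$ from $b$ as follows. Replace each side $c_\theta(\xi_i)$ by $c_\theta(\eta_i)$. Replace each constant side $\theta$ whose cofinality $\kappa$ belongs to $T$ by $c_\theta(\eta_\kappa)$. Keep the remaining sides. Define
\[
E_n(\bar\eta)=\bigcup\setn{e_m(\bar\gamma)}{\bar\gamma\in b[\bar\eta]} .
\]
This map is monotone and belongs to $M$.

We prove (b). By (\ref{eq-nu}), there are $m$, $b\in\Sigma_m$ and $\bar\gamma\in b(\bar\xi)\setminus\nu_m(I)$. The maps $c_\theta$ are continuous and cofinal, so $\bar\gamma\in b[\bar\eta]$ for some $\bar\eta\in A(\bar\xi)$. By (\ref{eq-e}), $I\subseteq e_m(\bar\gamma)\subseteq E_n(\bar\eta)$, where $n$ is the index of $(m,b)$.

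We prove (a) first for $\bar\xi^0$. Let $(m,b)$ be the $n$-th pair. Call a box $B\subseteq b(\bar\xi^0)$ {\it small} if $H(\bar\xi^0)\not\subseteq\bigcup_{\bar\gamma\in B}e_m(\bar\gamma)$. If $B$ has a greatest element, then it is small by (\ref{eq-e}). If $B$ is the union of a monotone $\kappa$-sequence of small boxes, where $\kappa$ is infinite, regular and not in $\spec(H(\bar\xi^0))$, then $B$ is small by the definition of $\spec$. By induction on the number of limit sides, $B$ is therefore small whenever each of its sides is a successor, or a limit whose cofinality is not in $\spec(H(\bar\xi^0))$.

Given $\bar\eta\in A(\bar\xi^0)$, add $1$ to each of the replaced sides of $b[\bar\eta]$. The resulting box is still contained in $b(\bar\xi^0)$. Its limit sides belong to $M$ and have cofinalities outside $T$, so it is small. Hence $H(\bar\xi^0)\not\subseteq E_n(\bar\eta)$.

Finally, let $A'(\bar\xi)=\setn{\bar\eta\in\lambda^r}{H(\bar\xi)\not\subseteq E_n(\bar\eta)}$. Both $A$ and $A'$ are continuous maps from $\Pi\bar\kappa$ to $\Is(\lambda^r)$, and both belong to $M$. We have shown that $A(\bar\xi^0)\subseteq A'(\bar\xi^0)$. By Lemma~\ref{lem-ind}, the inclusion holds for every $M$-frame of type $\bar\kappa$.
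\end{proof}

We shall apply these lemmas to tuples which are not themselves frames. Let $M$ be a model, $\bar\theta\in M\cap(\lambda+1)^k$ and $U\subseteq\{1,\dots,k\}$. A tuple $\bar\gamma\in\lambda^k$ is {\it generic for} $(M,\bar\theta,U)$ if
\begin{itemize}
\item $\gamma_i=\theta_i$ for $i\notin U$, and
\item $\cf\theta_i>\omega$ and $\gamma_i\in C(M,\theta_i)$ for $i\in U$.
\end{itemize}
By (\ref{eq-club}), for $i\in U$ we then have $\gamma_i=c_{\theta_i}(\zeta_i)$ for a unique $\zeta_i\in C(M,\cf\theta_i)$. We call the $\zeta_i$ the {\it indices} of $\bar\gamma$. The {\it pattern} of $\bar\gamma$ is the relation $\setn{(i,j)\in U^2}{\zeta_i\le\zeta_j}$.

By (\ref{eq-sep}), the distinct indices, in increasing order, form an $M$-frame $\bar\xi$ of some type $\bar\kappa$. Define $g:\Pi\bar\kappa\to\lambda^k$ by letting the $i$-th coordinate of $g(\bar\alpha)$ be $\theta_i$ if $i\notin U$, and $c_{\theta_i}(\alpha_j)$ if $i\in U$ and $\zeta_i=\xi_j$. Then $g\in M$ and $g(\bar\xi)=\bar\gamma$. Both $\bar\kappa$ and $g$ depend only on $\bar\theta$, $U$ and the pattern. We call $g$ the {\it parametrization} of $\bar\gamma$.

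For a monotone $D:\lambda^{k'}\to\Is(P)$ and $V\subseteq\{1,\dots,k'\}$, put
\[
D^V(\bar\alpha)=\bigcup\setn{D(\bar\beta)}{\bar\beta\le\bar\alpha,\text{ and }\beta_i<\alpha_i\text{ for all }i\in V}.
\]
The map $D^V$ is monotone, $D^\emptyset=D$, and $D^V\subseteq D$ pointwise. We apply a map on $\lambda^{k'}$ to longer sequences by ignoring the extra coordinates. With $g$ as above:
\begin{equation}\label{eq-cont}
\text{if $k'\le k$ and $U\cap\{1,\dots,k'\}\subseteq V$, then $D^V\circ g$ is continuous.}
\end{equation}
Indeed, let $\bar\xi'\in\Pi\bar\kappa$ consist of limit ordinals, and let $\bar\beta$ occur in the union defining $D^V(g(\bar\xi'))$. By the continuity of the maps $c_{\theta_i}$, it also occurs in the union defining $D^V(g(\bar\alpha))$ for some $\bar\alpha\ll\bar\xi'$.

\section{Every well quasi-ordering is in the class $\classw$}\label{S4}

We attach to each $I\in\Is(P)$ a finite set $Z(I)$ of initial segments, none of which contains $I$. To do so, we approach $I$ from above by a finite search, and record some sets that are rejected on the way. The records are chosen so that, when two suitably ordered searches part, one of them records a set containing everything that remains of the other.

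We first extend the notation $C(M,\theta)$ to all nonzero $\theta\le\lambda$ in $M$. If $\theta$ is a successor, let $C(M,\theta)=\{\theta-1\}$. If $\cf\theta=\omega$, let $C(M,\theta)=c_\theta[\omega]$. Fix a model $M_0$. For each model $M$ and $\beta<\lambda$, fix a model $M[\beta]\supseteq M\cup\{\beta\}$. For each $M$ and $H$ as in Lemma~\ref{lem-test}, fix objects $r$, $E_n$, $A$ given by that lemma. None of these choices depends on $I$. We write $\bar\gamma[i/\beta]$ for the tuple $\bar\gamma$ with its $i$-th coordinate replaced by $\beta$.

\begin{definition}
A {\it state} is a triple $(M,D,\bar\theta)$ in which $M$ is a model and, for some $k<\omega$, $D\in M$ is a monotone map $\lambda^k\to\Is(P)$ and $\bar\theta\in M\cap(\lambda+1)^k$.

A {\it position for} $I$ is a state together with a tuple $\bar\gamma\le\bar\theta$ which is a minimal element of $\setn{\bar\alpha\in\lambda^k}{I\subseteq D(\bar\alpha)}$. Its {\it value} is $D(\bar\gamma)$.
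\end{definition}

The {\it search for} $I$ starts at the position with $M=M_0$, $k=0$ and value $P$. Suppose that it has reached $(M,D,\bar\theta;\bar\gamma)$, and let $U=\setn{i}{\gamma_i<\theta_i}$. In the four cases below, ``generic'' means generic for $(M,\bar\theta,U)$.

\medskip\noindent
{\bf Case 1:} {\it $\bar\gamma$ is not generic.}
Take the least $i\in U$ such that $\cf\theta_i\le\omega$ or $\gamma_i\notin C(M,\theta_i)$, and write $C=C(M,\theta_i)$. Let $\beta=\min(C\setminus\gamma_i)$, so that $\gamma_i\le\beta<\theta_i$. If $C\cap\gamma_i$ is nonempty, then it has a greatest element $\beta'$, and we record $D(\bar\gamma[i/\beta'])$. Otherwise we record nothing. The next position is
\[
(M[\beta],\,D,\,\bar\theta[i/\beta];\ \bar\gamma).
\]

\noindent
{\bf Case 2:} {\it $\bar\gamma$ is generic and $I\not\subseteq D^U(\bar\gamma)$.}
Take the least $i\in U$ such that $I\not\subseteq D^{V\cup\{i\}}(\bar\gamma)$, where $V=\setn{j\in U}{j<i}$. Then $I\subseteq D^V(\bar\gamma)$. We record $D^{V\cup\{i\}}(\bar\gamma)$. The next position is
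\[
(M[\gamma_i],\,D^V,\,\bar\theta[i/\gamma_i];\ \bar\gamma).
\]

\noindent
{\bf Case 3:} {\it $\bar\gamma$ is generic and $I\subsetneq D^U(\bar\gamma)$.}
Let $\zeta_i$, $\bar\xi$ and $g$ be the indices, the frame and the parametrization of $\bar\gamma$. By (\ref{eq-cont}), Lemma~\ref{lem-test} applies to $M$ and $H=D^U\circ g$. Let $n$ be least such that $I\subseteq E_n(\bar\eta)$ for some $\bar\eta\in A(\bar\xi)$, and choose a minimal such $\bar\eta$. We record the sets
\begin{align}
&D^U(\bar\gamma)\cap E_m(\bar\eta)&&\text{for }m<n,\label{rec-1}\\
&D^U(\bar\gamma[i/c_{\theta_i}(\zeta_j)])&&\text{for }i,j\in U\text{ with }\zeta_j<\zeta_i.\label{rec-2}
\end{align}
Define $D'$ on $\lambda^{k+r}$ by $D'(\bar\alpha{}^\frown\bar\beta)=D^U(\bar\alpha)\cap E_n(\bar\beta)$. The next position is
\[
(M,\,D',\,\bar\theta{}^\frown\langle\lambda,\dots,\lambda\rangle;\ \bar\gamma{}^\frown\bar\eta).
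\]

\noindent
{\bf Case 4:} {\it $\bar\gamma$ is generic and $I=D^U(\bar\gamma)$.}
The search stops, and nothing is recorded.

\medskip
In Cases 1--3 we do obtain a position for $I$. Minimality is preserved because the new map is pointwise contained in the old one. In Case~3 we also use the minimality of $\bar\eta$ and the fact that $A(\bar\xi)$ is an initial segment. A coordinate $\gamma_i$ never changes once it has been introduced.

The successive values contain $I$ and are weakly decreasing. In Case~3 the new value is properly contained in $D^U(\bar\gamma)$, by Lemma~\ref{lem-test}(a). Since $\Is(P)$ is well founded, Case~3 occurs finitely often. In Cases 1 and 2 the tuple $\bar\theta$ keeps its length and strictly decreases. Hence the search stops.

Number the positions from $0$. Let $Z_\ell(I)$ be the set of records made at position $\ell$, and let $Z(I)=\bigcup_\ell Z_\ell(I)$. Every member of $Z_\ell(I)$ is contained in the value of position $\ell$. Moreover,
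\begin{equation}\label{eq-reject}
I\not\subseteq R\quad\text{for every }R\in Z(I).
\end{equation}
For Case~1 and for (\ref{rec-2}) this follows from the minimality of $\bar\gamma$. For Case~2 it follows from the choice of $i$, and for (\ref{rec-1}) from the choice of $n$.

For sets $Z,Z'\subseteq\Is(P)$, write $Z\preceq Z'$ if each member of $Z$ is contained in a member of $Z'$. Call a pair $(I,J)$ {\it good} if
\[
Z(I)\preceq Z(J)\quad\text{and}\quad\{I\}\preceq Z(J)\cup\{J\}.
\]

\begin{proposition}\label{prop-good}
For every array $f:[S]^\omega\to\Is(P)$ there is $X$ such that the pair $(f(X),f(X^-))$ is good.
\end{proposition}

\begin{proof}
Suppose not. Given $X$, we write $I=f(X)$ and $J=f(X^-)$. The value of position $\ell+1$ in the search for $I$ contains $I$ and all records made from that position on. So we have the following criterion.
\begin{itemize}
\item[$(*)$] If $Z_h(I)\preceq Z_h(J)$ for all $h\le\ell$, and the value of position $\ell+1$ for $I$ is contained in a member of $Z_\ell(J)$, then $(I,J)$ is good.
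\end{itemize}
We denote objects from the search for $f(X)$ by $\bar\gamma(X)$, $\zeta_i(X)$, $n(X)$, and so on. They are functions of $f(X)$, so they form arrays.

\medskip\noindent
{\bf Claim 1.} {\it There are infinite sets $S=S_0\supseteq S_1\supseteq\cdots$ and states $(M_\ell,D_\ell,\bar\theta^\ell)$, $\ell<\omega$, with the following properties.

{\rm (i)} For $X\in[S_\ell]^\omega$, the search for $f(X)$ reaches position $\ell$, with the state $(M_\ell,D_\ell,\bar\theta^\ell)$, and $Z_h(I)\preceq Z_h(J)$ for all $h<\ell$.

{\rm (ii)} On $[S_{\ell+1}]^\omega$, the set $U=U_\ell$ and the case which applies at position $\ell$ are constant.

{\rm (iii)} If this is Case~3, then the pattern is also constant on $[S_{\ell+1}]^\omega$. Moreover, for $X\in[S_{\ell+1}]^\omega$ and $i,j\in U_\ell$,
\[
\zeta_j(X)<\zeta_i(X)\ \Longrightarrow\ \zeta_j(X^-)<\zeta_i(X).
\]}

\noindent{\it Proof.}
Property (i) is clear for $\ell=0$. Suppose that it holds for $\ell$, and write $(M,D,\bar\theta)$ for the state. By Proposition~\ref{prop-facts}(a), choose $S_{\ell+1}\subseteq S_\ell$ so that, on $[S_{\ell+1}]^\omega$:
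\begin{itemize}
\item $U$ and the case are constant, and so are $i$ in Cases 1 and 2 and the pattern in Case~3;
\item $\bar\gamma(X)\le\bar\gamma(X^-)$ for all $X$;
\item in Case~3, also $n(X)\le n(X^-)$ and $\bar\eta(X)\le\bar\eta(X^-)$ for all $X$.
\end{itemize}
The last item makes sense because the state, $U$ and the pattern determine $g$, and therefore $r$ and the maps $E_n$. Below, $X$ ranges over $[S_{\ell+1}]^\omega$.

In Case~4 we would have $I=D^U(\bar\gamma(X))\subseteq D^U(\bar\gamma(X^-))=J$ and $Z(I)\preceq Z(J)$. So this case is impossible. In the other cases, monotonicity gives $Z_\ell(I)\preceq Z_\ell(J)$. Here we use that $C\cap\gamma_i(X)\subseteq C\cap\gamma_i(X^-)$ in Case~1, and that $\zeta_j(X)\le\zeta_j(X^-)$ in Case~3. It remains to show that the next state is constant, and to check (iii).

In Case~1, suppose that $\beta(X)<\beta(X^-)$. Then $\beta(X)\in C\cap\gamma_i(X^-)$, so $\gamma_i(X)\le\beta(X)\le\beta'(X^-)$. Thus $D(\bar\gamma(X))$ is contained in the record made for $J$, and $(*)$ gives a good pair. Hence $\beta(X)=\beta(X^-)$ for all $X$. By Proposition~\ref{prop-facts}(b), $\beta$ is constant, and so is the next state.

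In Case~2, if $\gamma_i(X)<\gamma_i(X^-)$, then $D^V(\bar\gamma(X))\subseteq D^{V\cup\{i\}}(\bar\gamma(X^-))$, and $(*)$ applies again. Hence $\gamma_i$ is constant, and so is the next state.

In Case~3, if $n(X)<n(X^-)$, then the next value for $I$ is contained in
\[
D^U(\bar\gamma(X^-))\cap E_{n(X)}(\bar\eta(X^-)),
\]
which is one of the records (\ref{rec-1}) for $J$. Hence $n$ is constant, and so is the next state. Finally, suppose that $\zeta_j(X)<\zeta_i(X)\le\zeta_j(X^-)$. Then
\[
\bar\gamma(X)\le\bar\gamma(X^-)[\,i/c_{\theta_i}(\zeta_j(X^-))\,].
\]
As the pattern is constant, $D^U(\bar\gamma(X))$ is contained in one of the records (\ref{rec-2}) for $J$. Once more $(*)$ gives a good pair. This proves (iii), and Claim~1.

\medskip
We shall assemble these states into an infinite descending sequence in $\Is(P)$. Let $k_\ell$ be the length of $\bar\theta^\ell$, and let $\Lambda$ be the set of all $\ell$ at which Case~3 applies. The set $\Lambda$ is infinite, since Cases 1 and 2 strictly decrease $\bar\theta$. The models $M_\ell$ increase with $\ell$.

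Let $K=\bigcup_\ell\{1,\dots,k_\ell\}$. For $i\in K$, the ordinals $\theta_i^\ell$ are weakly decreasing in $\ell$, so they have an eventual value $\theta_i$. Say that $\ell$ is {\it late for} $i$ if $i\le k_\ell$ and $\theta_i^\ell=\theta_i$. For such $\ell$ and $X\in[S_{\ell+1}]^\omega$, we have $i\in U_\ell$ if and only if $\gamma_i(X)<\theta_i$. Since the sets $S_\ell$ decrease, whether $i\in U_\ell$ is the same for all $\ell$ late for $i$. Let $U_\infty$ be the set of those $i$ for which it holds. Since $\theta_i\le\theta_i^\ell$, we have
\begin{equation}\label{eq-U}
U_\infty\cap\{1,\dots,k_\ell\}\subseteq U_\ell\quad\text{for every }\ell.
\end{equation}

Let $i\in U_\infty$. At a position $\ell\in\Lambda$ which is late for $i$, the index $\zeta_i(X)$ is determined by $\gamma_i(X)=c_{\theta_i}(\zeta_i(X))$. So it does not depend on $\ell$. For $i,j\in U_\infty$, put $i\sqsubseteq j$ if $\zeta_i(X)\le\zeta_j(X)$ for all $X\in[S_{\ell+1}]^\omega$, where $\ell\in\Lambda$ is late for both $i$ and $j$. By Claim~1(iii), this is independent of $\ell$ and defines a linear quasi-order on $U_\infty$.

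\medskip\noindent
{\bf Claim 2.} {\it The quasi-order $\sqsubseteq$ is well founded.}

\medskip\noindent{\it Proof.}
Suppose that $i_0,i_1,\dots$ is strictly decreasing. Choose $\ell_0<\ell_1<\cdots$ in $\Lambda$ with $\ell_s$ late for $i_s$ and $i_{s+1}$. Choose integers $a_0<a_1<\cdots$ with $a_s\in S_{\ell_s+1}$, and let $X_s=\{a_s,a_{s+1},\dots\}$. Then $X_s\subseteq S_{\ell_s+1}$ and $X_{s+1}=X_s^-$. By Claim~1(iii),
\[
\zeta_{i_0}(X_0)>\zeta_{i_1}(X_1)>\zeta_{i_2}(X_2)>\cdots,
\]
which is impossible. This proves Claim~2.

\medskip
Thus the equivalence classes of $\sqsubseteq$ form a countable well-ordering. By (\ref{eq-sep}), $i\sqsubseteq j$ implies $\cf\theta_i\le\cf\theta_j$, and all these cofinalities are uncountable. By recursion on the classes, we can therefore choose
\[
\zeta_i^*\in\bigcap\setn{C(M_\ell,\cf\theta_i)}{\ell\text{ is late for }i}\qquad(i\in U_\infty)
\]
so that $\zeta_i^*\le\zeta_j^*$ if and only if $i\sqsubseteq j$. Define $\bar\gamma^*\in\lambda^K$ by $\gamma_i^*=c_{\theta_i}(\zeta_i^*)$ for $i\in U_\infty$, and $\gamma_i^*=\theta_i$ otherwise. For $\ell\in\Lambda$ let $H_\ell=D_\ell^{U_\ell}$.

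\medskip\noindent
{\bf Claim 3.} {\it If $\ell<\ell'$ are in $\Lambda$, then $H_{\ell'}(\bar\gamma^*)\subsetneq H_\ell(\bar\gamma^*)$.}

\medskip\noindent{\it Proof.}
Pointwise we have $H_{\ell'}\subseteq D_{\ell'}\subseteq D_{\ell+1}\subseteq H_\ell$, so only strictness is in question. Let $k=k_{\ell'}$. Choose $h\in\Lambda$, $h\ge\ell'$, which is late for all $i\le k$. Take $X\in[S_{h+1}]^\omega$, and let $\bar\gamma\in\lambda^k$ be the tuple at position $\ell'$ of the search for $f(X)$. That search used Case~3 at position $\ell$, so
\[
H_{\ell'}(\bar\gamma)\subseteq D_{\ell+1}(\bar\gamma)\subsetneq H_\ell(\bar\gamma).
\]
It also used Case~3 at position $h$. Hence $\bar\gamma$ is generic for
\[
(M_h,\ \langle\theta_1,\dots,\theta_k\rangle,\ U_\infty\cap\{1,\dots,k\}).
\]
So is $\langle\gamma_1^*,\dots,\gamma_k^*\rangle$, with the same pattern. The two tuples are therefore the images of two $M_h$-frames of the same type under one parametrization $g$. The maps $H_\ell\circ g$ and $H_{\ell'}\circ g$ belong to $M_h$, and they are continuous by (\ref{eq-cont}) and (\ref{eq-U}). Since $H_\ell(\bar\gamma)\not\subseteq H_{\ell'}(\bar\gamma)$, Lemma~\ref{lem-ind} gives $H_\ell(\bar\gamma^*)\not\subseteq H_{\ell'}(\bar\gamma^*)$. This proves Claim~3.

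\medskip
Since $\Lambda$ is infinite, Claim~3 contradicts the well-foundedness of $\Is(P)$.
\end{proof}

\begin{theorem}\label{thm-main}
For every well quasi-ordering $P$, the algebra $F(P)$ is generated by a better quasi-ordered sublattice of $L(P)$.
\end{theorem}

\begin{proof}
By \cite[Theorem~2.2]{ABKR} (see also \cite[Section~3]{ABK}), $F(P)$ is the clopen algebra of the closed subspace of $2^P$ formed by the final segments, and $x_p$ is the set of final segments containing $p$. Passing to complements, we identify $F(P)$ with the clopen algebra of $\Is(P)$, where $x_p=\setn{I}{p\notin I}$.

For $R\in\Is(P)$ let $[R]=\setn{J\in\Is(P)}{J\subseteq R}$. This is the intersection of the sets $x_p$ over the finitely many minimal elements $p$ of $P\setminus R$. Hence, for $I\in\Is(P)$, the sets
\[
z(I)=\bigcup_{R\in Z(I)}[R]\qquad\text{and}\qquad v(I)=z(I)\cup[I]
\]
belong to $L(P)\cup\{0,1\}$. Let $G$ consist of all the sets $z(I)$ and $v(I)$ other than $0$ and $1$.

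If $(I,J)$ is good, then $z(I)\subseteq z(J)$ and $v(I)\subseteq v(J)$. By choosing a preimage for each value, we can write any array in the range of $z$ as $z\circ f$, with $f$ an array in $\Is(P)$. So the range of $z$ is bqo by Proposition~\ref{prop-good}. The same holds for $v$. Thus $G$ is bqo, and so is the sublattice of $L(P)$ which it generates.

It remains to see that $G$ generates $F(P)$. By Stone duality, it suffices to show that $G$ separates the points of $\Is(P)$. Let $I\ne J$, say $J\not\subseteq I$. By (\ref{eq-reject}), $I\in v(I)\setminus z(I)$. This difference is contained in $[I]$, so it does not contain $J$. Hence $v(I)$ or $z(I)$ separates $I$ from $J$.
\end{proof}

\begin{corollary}\label{cor-classes}
{\rm (a)} $\gbqo^+=\gwqo^+=\WQO$.

{\rm (b)} If a Boolean algebra $B$ is generated by a wqo subset $W$, then $B$ is generated by a bqo sublattice of the lattice generated by $W$.

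{\rm (c)} $\gbqo=\gwqo$.

{\rm (d)} Every well-founded member of $\gwf$ belongs to $\gbqo^+$.
\end{corollary}

\begin{proof}
(a) Theorem~\ref{thm-main} and Theorem~A give $\WQO\subseteq\gbqo^+\subseteq\gwqo^+\subseteq\WQO$.

(b) The inclusion of $W$ in $B$ induces a homomorphism from $F(W)$ onto $B$. Take the image of the lattice given by Theorem~\ref{thm-main}.

(c) This follows from (b).

(d) By \cite[Theorem~1.3]{ABKR}, a member of $\gwf$ has no infinite antichain. If it is also well founded, then it is wqo.
\end{proof}

Thus parts (1) and (2) of \cite[Question~1.2]{ABK} have positive answers. Part (3), which asks for a well-founded poset in $\gwqo\setminus\gbqo^+$, has a negative answer.

\section{Examples}\label{S5}

We give one example for each of the two main theorems.

\subsection{A better quasi-ordering which needs codings of unbounded length}

Let $Q_d=\omega_1\times\dots\times\omega_{d+1}$ for $d<\omega$. The example is the ordered sum $Q_0+Q_1+\cdots$, which is bqo as a well-ordered sum of bqos. By the next theorem, in any partition of it as in Theorem~\ref{thm-dec} the lengths of the codings are unbounded.

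\begin{theorem}
$Q_d$ is not a countable union of sets which have codings of length at most $d$.
\end{theorem}

\begin{proof}
Suppose that it is. Every countable subset of $Q_d$ is bounded, so one of the sets, say $Q$, is cofinal. Let $\varphi$ be its coding, and let $D$ be the initial segment generated by $\varphi[Q]$. For $1\le i\le d+1$ and $\alpha<\omega_i$, let $D^i_\alpha$ be the initial segment generated by $\setn{\varphi(p)}{p\in Q,\ p_i<\alpha}$. For each $i$, these sets increase with $\alpha$ and have union $D$.

The set $D$ is a finite union of nonempty boxes. For each such box $B$ there is $i\le d+1$ such that no side of $B$ has cofinality $\omega_i$. Then $B\subseteq D^i_\alpha$ for some $\alpha<\omega_i$. This follows by induction on the number of limit sides, since a monotone map from a regular cardinal $\kappa\ne\omega_i$ into $\omega_i$ is bounded.

Hence $D=\bigcup_iD^i_{\alpha_i}$ for some $\bar\alpha\in Q_d$. Take $q\in Q$ with $q\ge\bar\alpha$. There are $i$ and $p\in Q$ such that $p_i<\alpha_i$ and $\varphi(q)\le\varphi(p)$. Then $q\le p$, although $p_i<q_i$. This is a contradiction.
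\end{proof}

\subsection{A well-founded countable union of better quasi-orderings whose algebra is not better generated}

Theorem~B and Corollary~\ref{cor-L} show that $L(P)$ is well founded and is a countable union of bqo sublattices. These two properties alone do not yield Theorem~\ref{thm-main}. Let $Y$ be the one-point compactification of the topological sum of the ordinal spaces $\{n\}\times\omega_n$, $1\le n<\omega$, and denote the added point by $\infty$.

\begin{theorem}
The clopen algebra of $Y$ is generated by a well-founded lattice which is the union of an increasing sequence of bqo sublattices. It is not generated by any wqo subset.
\end{theorem}

\begin{proof}
The finite unions of sets $\{n\}\times[0,\alpha]$ form a lattice which separates points. It is isomorphic to the lattice of finitely supported members of $\prod_{n\ge1}\omega_n$. So it is an increasing union of initial segments isomorphic to $\omega_1\times\dots\times\omega_n$. This proves the first assertion.

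Suppose that a wqo $W$ generates the algebra. For $y\in Y$ let $I_y=\setn{w\in W}{y\notin w}$. These are distinct initial segments of $W$. The set $\setn{y}{I_y\subseteq I_\infty}$ is the intersection of the finitely many minimal members of $W\setminus I_\infty$, so it is a neighbourhood of $\infty$.

Fix $n\ge1$. The points $(n,\beta)$ converge to $\infty$ as $\beta$ tends to $\omega_n$. Hence $I_{(n,\beta)}\subsetneq I_\infty$ for all large $\beta$, and each $w\in I_\infty$ belongs to $I_{(n,\beta)}$ for all large $\beta$. The sets $\bigcap_{\alpha\le\beta<\omega_n}I_{(n,\beta)}$, for $\alpha<\omega_n$, therefore witness that $\omega_n\in\spec(I_\infty)$. As $n$ was arbitrary, this contradicts Lemma~\ref{lem-spec}.
\end{proof}

\end{document}
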